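\documentclass[11pt, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The conformal spectrum of the torus]{The conformal spectrum of the torus and an exact Weyl formula for harmonic maps}
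\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda_k$ be the supremum of the $k$-th Laplace eigenvalue over the metrics of unit area in a conformal class on the torus. We show that in every conformal class
$$\Lambda_k=\Lambda_{k-1}+8\pi$$
for all but finitely many $k$, and that for these $k$ no maximal metric exists. We also prove $\Lambda_k\le 8\pi k+C$ with an absolute constant $C$. This is the conjecture of Kao, Lai and Osting up to the value of $C$. Both results come from an exact identity. For a harmonic map $F$ from a torus to a sphere, the number of negative eigenvalues of $-\Delta-|\nabla F|^2$, averaged over all quasi-momenta, equals the Weyl term $\frac1{4\pi}\int|\nabla F|^2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Maximal eigenvalues on the torus}

Let $M$ be a closed surface, and let $0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\dots$ be the Laplace eigenvalues of a Riemannian metric $g$ on $M$. For a conformal class $c$ put
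\[
\Lambda_k(M,c):=\sup_{g\in c}\lambda_k(g)\Area(M,g),\qquad \Lambda_k(M):=\sup_c\Lambda_k(M,c).
\]
These numbers grow at most linearly in $k$ by a theorem of Korevaar \cite{Korevaar}, see also \cite{Hassannezhad}. Colbois and El Soufi \cite{CE} named the sequence $\Lambda_k(M,c)$ the conformal spectrum. By attaching a round sphere through a thin neck, they showed that
\begin{equation}\label{eq:gap}
\Lambda_k(M,c)\ge\Lambda_{k-1}(M,c)+8\pi,\qquad k\in\N .
\end{equation}
The basic problems are to compute these suprema and to decide whether they are attained. Both have been solved for the sphere, where $\Lambda_k=8\pi k$ by Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP1}, and for the projective plane, where $\Lambda_k=4\pi(2k+1)$ by Karpukhin \cite{Karpukhin}. In both cases \eqref{eq:gap} is an equality for all $k\ge2$.

The next surface is the torus $T^2$. Nadirashvili \cite{Nadirashvili} proved $\Lambda_1(T^2)=8\pi^2/\sqrt3$. On the basis of numerical computations, Kao, Lai and Osting \cite{KLO} conjectured that
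\begin{equation}\label{eq:KLO}
\Lambda_k(T^2)=\frac{8\pi^2}{\sqrt3}+8\pi(k-1),\qquad k\in\N .
\end{equation}
The lower bound follows from \eqref{eq:gap}. The best upper bound for large $k$ that we are aware of is $\Lambda_k(T^2)\le16\pi k$, see \cite{KNPP2}. We also know of no conformal class on an orientable surface of positive genus in which the existence of maximal metrics has been decided for large $k$.

We settle this existence problem in every conformal class on the torus. Such a class $c$ is represented by $\C/(\Z+(s+i\tau)\Z)$ with $|s|\le\frac12$, $\tau>0$ and $s^2+\tau^2\ge1$. We write $\tau(c):=\tau\ge\frac{\sqrt3}2$.

\begin{theorem}[Conformal spectrum of the torus]\label{thm:conformal}
There is an absolute constant $C_0$ with the following property. If $c$ is a conformal class on $T^2$ and $k>C_0\tau(c)$, then
\[
\Lambda_k(T^2,c)=\Lambda_{k-1}(T^2,c)+8\pi,
\]
and no Riemannian metric in $c$ attains $\Lambda_k(T^2,c)$.
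\end{theorem}

Thus the conformal spectrum of any torus is determined by finitely many of its terms. Our second result is uniform in the conformal class.

\begin{theorem}[Maximal eigenvalues of the torus]\label{thm:torus}
There is an absolute constant $C$ such that
\[
\frac{8\pi^2}{\sqrt3}+8\pi(k-1)\le\Lambda_k(T^2)\le8\pi k+C,\qquad k\in\N .
\]
\end{theorem}

In view of \eqref{eq:gap}, the sequence $\Lambda_k(T^2)-8\pi k$ therefore increases to a finite limit. Conjecture \eqref{eq:KLO} says that this limit is the first term of the sequence. We do not prove that.

\subsection{An exact Weyl formula for harmonic maps}

Maximal metrics are induced by harmonic maps to spheres, and both theorems follow from an eigenvalue count for such maps. Let $T=\C/\Gamma$ be a flat torus of area one and let $F\colon T\to S^n\subset\R^{n+1}$ be a non-constant harmonic map. With $\partial=\partial/\partial z$ and $\db=\partial/\partial\bar z$, this means
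\begin{equation}\label{eq:harmonic}
\partial\db F=-wF,\qquad w:=|\partial F|^2=\tfrac14|\nabla F|^2 .
\end{equation}
We put
\[
\phi:=\frac1{4\pi}\int_T|\nabla F|^2=\frac1\pi\int_Tw .
\]
Let $\ind F$ be the number of negative eigenvalues of $-\Delta-|\nabla F|^2$, and let $\nul F$ be the dimension of its kernel. These are the spectral index and nullity of \cite{Karpukhin}. The number $\phi$ is the value which Weyl's law predicts for $\ind F$. There is no semiclassical parameter, however, and $w$ may concentrate at many different scales.

For $b\in\C$ let $N(b)$ be the number of negative eigenvalues of the self-adjoint operator
\[
H_b:=-(\partial-\bar b)(\db+b)-w\qquad\text{in }L^2(T).
\]
Then $N(0)=\ind F$. The parameter $b$ is the quasi-momentum. The function $N$ is periodic with respect to the lattice $\Gamma^*:=\pi\Gamma$, which has covolume $\pi^2$. For $b\notin\Gamma^*$ the operator $\db+b$ is invertible, and we define a compact operator on scalar functions by
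\begin{equation}\label{eq:K}
K_bu:=F\cdot(\db+b)^{-1}(u\,\db F).
\end{equation}

\begin{theorem}[Exact Weyl formula for harmonic tori]\label{thm:exact}
If $b\notin\Gamma^*$ and $H_b$ is invertible, then $N(b)$ is the number of eigenvalues $\kappa$ of $K_b$ with $\re\kappa>\frac12$, counted with algebraic multiplicity. Moreover,
\begin{equation}\label{eq:exact}
\frac1{\pi^2}\int_{\C/\Gamma^*}N(b)\,\dd A(b)=\phi .
\end{equation}
\end{theorem}

The value which matters for eigenvalue maximization is $N(0)$. The point $b=0$ is exceptional, because the components of $F$ lie in the kernel of $H_0$. We can nevertheless compare $N(0)$ with the average.

\begin{theorem}[Weyl law for the index]\label{thm:index}
There is an absolute constant $C$ such that every non-constant harmonic map $F$ from a torus with $\tau(c)=\tau$ to a sphere of any dimension satisfies
\[
|\ind F-\phi|+\nul F\le C\bigl(\tau+\sqrt{\tau\phi}\,\bigr).
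\]
\end{theorem}

A maximal metric for $\lambda_k$ would give a harmonic map with $\ind F\le k\le\phi/2$. Theorem~\ref{thm:index} rules this out for large $k$.

Our starting point is an idea of Baur \cite{Baur}. To count the Dirichlet eigenvalues of a disk, he keeps the energy fixed and treats the angular momentum as a continuous variable. The eigenvalues become the integer points on a family of zero curves, and the Weyl term appears exactly, through a sum rule obtained from the argument principle. We do the same with the quasi-momentum in place of the angular momentum. At zero energy, the complex quasi-momenta which admit a solution form a complex curve. We show that for a harmonic map the real quasi-momenta cut this curve into two halves, and that $N(b)$ is the number of points of one half which lie over $b$. The sum rule says that this half has projected area $\pi^2\phi$, and it follows from a residue at infinity. The same structure bounds the area of the curve near the real locus by a multiple of $\sqrt\phi$. This controls the remainder.

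The curve itself is classical \cite{DKN,Krichever}. For harmonic tori it is closely related to the spectral curve of Hitchin \cite{Hitchin}, and formulas which express the energy as a residue are known in that theory \cite{Hitchin,FLPP}. To our knowledge, the identification of $N(b)$ with a count of points on the curve and Theorem~\ref{thm:index} are new. On the sphere, comparable index bounds are available through \cite{MontielRos,Karpukhin}. They use that harmonic maps of $S^2$ come from holomorphic curves, which is false on the torus.

\subsection{Further results and open questions}

In Section~\ref{sec:extensions} we show that the error term in Theorem~\ref{thm:index} cannot be reduced in order, either for fixed $\tau$ or for $\phi$ comparable to $\tau$. We also obtain a Weyl law for the Morse index of minimal tori in $S^3$ and of constant mean curvature tori in $\R^3$.

Two questions remain open. The first is the value of the constant in Theorem~\ref{thm:torus}. The second is whether Theorem~\ref{thm:conformal} holds in higher genus. Our argument needs the invertibility of $\db+b$, and for genus at least two the twisted $\db$-operator has non-zero index.

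\subsection{Organization of the paper and notation}

Section~\ref{sec:inertia} relates $H_b$ to $K_b$. In Section~\ref{sec:curve} we describe the zero curve and prove the sum rule. Theorems~\ref{thm:exact} and~\ref{thm:index} are proved in Section~\ref{sec:weyl}, and Theorems~\ref{thm:conformal} and~\ref{thm:torus} in Section~\ref{sec:conformal}. The last section contains examples and applications.

The letter $C$ denotes absolute constants, while $C_F$ and $c_F$ denote positive constants which may depend on $F$ and $T$. A dot is the complex bilinear product on $\C^{n+1}$. Norms and inner products are those of $L^2(T)$. We abbreviate $\partial_a:=\partial+a$ and $\db_b:=\db+b$. The functions $e_\beta(z)=\exp(\beta\bar z-\bar\beta z)$, $\beta\in\Gamma^*$, form an orthonormal basis of $L^2(T)$, and $\db e_\beta=\beta e_\beta$, $\partial e_\beta=-\bar\beta e_\beta$.

\section{Counting negative eigenvalues at fixed quasi-momentum}\label{sec:inertia}

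For $(a,b)\in\C^2$ let
\[
H_{a,b}:=-\partial_a\db_b-w ,
\]
so that $H_b=H_{-\bar b,b}$. For $b\notin\Gamma^*$ put $M_b:=-\partial-\db_b^{-1}w$. This operator has compact resolvent, and
\begin{equation}\label{eq:HM}
H_{a,b}=\db_b(M_b-a).
\end{equation}
For a scalar function $u$ we write
\[
v:=\db_b^{-1}(u\,\db F),\qquad G_{a,b}u:=\partial_av-F\,\partial_au .
\]
Thus $K_bu=F\cdot v$. The next lemma contains everything we use about the harmonic map equation.

\begin{lemma}\label{lem:identities}
Let $a\in\C$, $b\notin\Gamma^*$ and $u\in H^1(T)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\db_bG_{a,b}u=F\,H_{a,b}u$. In particular, $G_{a,b}u=0$ if and only if $H_{a,b}u=0$.
\item $K_bM_bu=M_bK_bu$.
\item If $H_{a,b}u=0$ and $\bar a\notin\Gamma^*$, then $H_{\bar b,\bar a}\bar u=0$ and $K_{\bar a}\bar u=\bar u-\overline{K_bu}$.
\item If $a=-\bar b$ and $q(u,u'):=\langle\partial_au,\partial_au'\rangle-\langle wu,u'\rangle$ is the form of $H_b$, then
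\begin{equation}\label{eq:lyapunov}
q(u,u)-2\re q(K_bu,u)=\|G_{a,b}u\|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We write $K=K_b$ and $G=G_{a,b}$. By density we may assume that $u$ is smooth. From \eqref{eq:harmonic} we get
\begin{equation}\label{eq:aux}
F\cdot\partial_av=\partial_aKu-\partial F\cdot v,\qquad \db_b(\partial F\cdot v)=w(u-Ku).
\end{equation}

(i) We have $\db_b\partial_av=\partial_a(u\,\db F)=-wuF+\db F\,\partial_au$ and $\db_b(F\partial_au)=\db F\,\partial_au+F\,\db_b\partial_au$. The difference is $F\,H_{a,b}u$.

(ii) Put $f=(M_b-a)u$. By (i) and \eqref{eq:HM},
\[
Gu=\db_b^{-1}(F\,\db_bf)=Ff-\db_b^{-1}(f\,\db F),
\]
and hence $F\cdot Gu=(1-K)(M_b-a)u$. On the other hand, \eqref{eq:aux} gives
\[
F\cdot Gu=-\partial_a(1-K)u-\db_b^{-1}w(1-K)u=(M_b-a)(1-K)u .
\]

(iii) The first assertion follows by complex conjugation. Since $Gu=0$, we have $\partial_a(Fu-v)=u\,\partial F$. Conjugating gives $\db_{\bar a}^{-1}(\bar u\,\db F)=F\bar u-\bar v$, and we take the product with $F$.

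(iv) For $a=-\bar b$ the adjoint of $\partial_a$ is $-\db_b$, and $\|\partial_av\|^2=\|\db_bv\|^2=\langle wu,u\rangle$. By \eqref{eq:aux},
\[
\langle\partial_av,F\partial_au\rangle=\langle\partial_aKu,\partial_au\rangle+\langle w(u-Ku),u\rangle=q(Ku,u)+\langle wu,u\rangle .
\]
Inserting this into $\|Gu\|^2=\|\partial_av\|^2+\|\partial_au\|^2-2\re\langle\partial_av,F\partial_au\rangle$ gives \eqref{eq:lyapunov}.
\end{proof}

Identity \eqref{eq:lyapunov} is a Lyapunov equation. We exploit it with the classical inertia argument of Ostrowski and Schneider \cite{OS}. Let $\mathcal H_b$ be the sum of the generalized eigenspaces of $K_b$ for the eigenvalues with real part larger than $\frac12$. It is a finite-dimensional space of smooth functions.

\begin{proposition}\label{prop:inertia}
If $b\notin\Gamma^*$ and $H_b$ is invertible, then $N(b)=\dim\mathcal H_b$.
\end{proposition}

\begin{proof}
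By Lemma~\ref{lem:identities}\,(i), the operator $G=G_{-\bar b,b}$ is injective. If $K_bu=\kappa u$ with $\re\kappa=\frac12$, then \eqref{eq:lyapunov} gives $Gu=0$. Hence there is no such eigenvalue. Since $K_b$ is compact on $H^1(T)$, we have an invariant decomposition $H^1(T)=\mathcal H_b\oplus\mathcal S$, where the spectrum of $K_b$ on $\mathcal S$ lies in $\{\re\kappa<\frac12\}$. For $u_t:=e^{t(K_b-1/2)}u$, identity \eqref{eq:lyapunov} reads
\[
\frac{\dd}{\dd t}\,q(u_t,u_t)=-\|Gu_t\|^2 .
\]
If $u\in\mathcal S$, then $u_t\to0$ as $t\to\infty$, so $q(u,u)\ge0$. If $0\ne u\in\mathcal H_b$, then $u_t\to0$ as $t\to-\infty$, so $q(u,u)<0$. The claim follows from the min-max principle.
\end{proof}

\section{Zeros as functions of the complex quasi-momentum}\label{sec:curve}

The operator $H_{a,b}(1-\partial\db)^{-1}$ differs from the identity by an element of the Schatten class $\mathfrak S_3$. Its regularized determinant $D(a,b)$ is an entire function on $\C^2$ which vanishes exactly when $H_{a,b}$ has a kernel. Let $X$ be the zero set of $D$.

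Locally, $D$ is a non-vanishing multiple of the determinant of any finite Schur complement of $H_{a,b}$. We use two standard consequences, see \cite{GS}. On every complex line, the order of a zero of $D$ is at least $\dim\ker H_{a,b}$. For $b\notin\Gamma^*$, the order of $D(\cdot,b)$ at $a$ is the algebraic multiplicity of $a$ as an eigenvalue of $M_b$, by \eqref{eq:HM}.

Conjugation by $e_\beta$ and complex conjugation show that $X$, with its multiplicities, is invariant under
\[
(a,b)\mapsto(a-\bar\beta,b+\beta),\quad\beta\in\Gamma^*,\qquad\text{and}\qquad\rho\colon(a,b)\mapsto(\bar b,\bar a).
\]
All these maps are isometries of $\C^2$ which preserve the function
\[
h:=a+\bar b .
\]
The self-adjoint operators $H_b$ correspond to $h=0$. The induced map $h\colon\C^2/\Gamma^*\to\C$ is proper, and its restriction to any complex curve is harmonic.

Let $3\delta$ be the length of a shortest non-zero vector of $\Gamma^*$. We call $a$ \emph{non-resonant} if $\dist(\bar a,\Gamma^*)>\delta$.

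\begin{lemma}\label{lem:far}\,
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $a$ is non-resonant and $|a|$ is large, then $D(a,\cdot)$ has exactly one zero with $|b|\le\delta$. It is simple and satisfies $ab=-\pi\phi+O(|a|^{-1})$.
\item Neither $a$ nor $b$ is constant on an irreducible component of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\partial_a\db_b$ is diagonal in the basis $e_\beta$, with entries $(a-\bar\beta)(b+\beta)$. For non-resonant $a$ we have $|a-\bar\beta|(1+|\beta|)\ge c_F|a|$ for all $\beta$.

(i) If $|b|\le\delta$, all entries with $\beta\neq0$ have modulus at least $c_F|a|$. So the Schur complement of $H_{a,b}$ on the constant functions exists for large $|a|$. It equals
\begin{equation}\label{eq:schur}
-ab-\pi\phi+O(|a|^{-1}),
\end{equation}
uniformly in $b$. The claim follows from Rouch\'e's theorem.

(ii) By symmetry it suffices to show that $X$ contains no line $\{b=b_0\}$. For $b_0\in\Gamma^*$ we may assume $b_0=0$ and use \eqref{eq:schur}. For $b_0\notin\Gamma^*$, all diagonal entries are large when $a$ is large and non-resonant, so $H_{a,b_0}$ is invertible.
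\end{proof}

Let $Y$ be the normalization of $X/\Gamma^*$. On $Y$ the function $h$ is harmonic and proper, and $b$ is a holomorphic map to $\C/\Gamma^*$. Also $h$ is nowhere locally constant, since $\dd a=-\dd\bar b$ on a complex curve would force $\dd a=\dd b=0$. The following proposition is the central step of the paper.

\begin{proposition}\label{prop:half}
Every irreducible component of $X$ has multiplicity one. There is a connected component $\Sigma$ of $Y\setminus h^{-1}(0)$ with the following properties:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Y\setminus h^{-1}(0)=\Sigma\cup\rho\Sigma$.
\item The part of $\Sigma$ where $|h|$ is large is the graph of a holomorphic function $b=-\pi\phi/a+O(a^{-2})$ over a neighbourhood of $a=\infty$.
\item For almost every $b_0\in\C/\Gamma^*$ we have $N(b_0)=\#\{p\in\Sigma:b(p)=b_0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X^\circ$ be the set of smooth points of $X$ at which $h\ne0$, $b\notin\Gamma^*$, $\bar a\notin\Gamma^*$, and both $a$ and $b$ are local coordinates. By Lemma~\ref{lem:far}\,(ii), it is obtained from $X\setminus h^{-1}(0)$ by removing a discrete set.

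\emph{Step 1: Positive points.} For $p=(a,b)\in X^\circ$ let $\mathcal G_p$ be the generalized eigenspace of $M_b$ for the eigenvalue $a$. Its dimension is the multiplicity of $X$ at $p$, and it depends continuously on $p$. By Lemma~\ref{lem:identities}\,(ii), it is invariant under $K_b$, and each eigenvalue $\kappa$ of $K_b$ on $\mathcal G_p$ has an eigenvector $u$ with $H_{a,b}u=0$.

Suppose that $\re\kappa=\frac12$. Then \eqref{eq:lyapunov} and Lemma~\ref{lem:identities}\,(i) give $H_{-\bar b,b}u=0$. Subtracting the two equations yields $h\,\db_bu=0$, which is impossible. So the number of eigenvalues of $K_b$ on $\mathcal G_p$ with $\re\kappa>\frac12$ is locally constant on $X^\circ$. We call $p$ \emph{positive} if this number is not zero.

If $p$ is not positive, there is an eigenvalue with $\re\kappa<\frac12$. By Lemma~\ref{lem:identities}\,(iii), the number $1-\bar\kappa$ is then an eigenvalue at $\rho p$, so $\rho p$ is positive. Let $\Sigma$ be the union of those components of $Y\setminus h^{-1}(0)$ which contain positive points. Removing a discrete set does not disconnect a Riemann surface. Hence all points of $\Sigma$ coming from $X^\circ$ are positive, and (i) holds. Since $X$ is not empty, neither is $\Sigma$.

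\emph{Step 2: Positive points with large $h$.} Let $(a,b)$ be positive, with $b$ in a fixed bounded fundamental domain and $|a|$ large. Take $u\neq0$ with $H_{a,b}u=0$ and $K_bu=\kappa u$, where $\re\kappa>\frac12$. Normalize it so that $v=\db_b^{-1}(u\,\db F)$ has norm one. Since $\db_bv=\kappa^{-1}(F\cdot v)\db F$ and $|\kappa|>\frac12$, we have $\|\partial v\|=\|\db v\|\le C_F$.

Write $v=fF+v^\perp$ with $F\cdot v^\perp=0$. By Lemma~\ref{lem:identities}\,(i), $\partial v+av$ is a multiple of $F$ at each point. Therefore $\|v^\perp\|\le C_F/|a|$, and in particular $\|f\|\ge\frac12$. Moreover $\db_bf=\db F\cdot v^\perp$. Hence
\[
\dist(b,\Gamma^*)\,\|f\|\le\|\db_bf\|\le C_F/|a| .
\]
It follows that every point of $\Sigma$ with large $|h|$ has a representative with $|b|\le C_F/|a|$.

\emph{Step 3: There is only one end.} By Step~2, the function $a$ maps the far part of $\Sigma$ properly to a region $\{|a|>R_1\}$, so it is a finite branched covering. By Lemma~\ref{lem:far}\,(i) its degree is at most one, and $X$ has multiplicity one along it.

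The function $h$ is unbounded on every component of $Y\setminus h^{-1}(0)$. Otherwise the component would be relatively compact, and $h$ would be constant on it by the maximum principle. So each component of $\Sigma$ contributes to the covering. Consequently $\Sigma$ is connected and the degree is exactly one. By (i), all irreducible components of $X$ have multiplicity one. On the far part of $\Sigma$ the product $ab$ is a bounded holomorphic function of $a$. Its value at infinity is $-\pi\phi$ by Lemma~\ref{lem:far}\,(i). This proves (ii).

\emph{Step 4: Counting.} The function $b\mapsto D(-\bar b,b)$ is real-analytic and not identically zero, since the plane $\{h=0\}$ is totally real. So for almost every $b\notin\Gamma^*$ the operator $H_b$ is invertible and all points of $X$ over $b$ belong to $X^\circ$. Fix such a $b$. The space $\mathcal H_b$ is invariant under $M_b$, and it is therefore the direct sum of its intersections with the spaces $\mathcal G_{(a,b)}$. These are one-dimensional by Step~3, and they lie in $\mathcal H_b$ exactly when $(a,b)$ is positive. Now (iii) follows from Proposition~\ref{prop:inertia}.
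\end{proof}

We put $\dd A_a=\frac i2\dd a\wedge\dd\bar a$ and $\dd A_b=\frac i2\dd b\wedge\dd\bar b$. The Euclidean area form of a complex curve in $\C^2$ is $\dd A_a+\dd A_b$.

\begin{lemma}\label{lem:sumrule}\,
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have the sum rule
\begin{equation}\label{eq:sumrule}
\int_\Sigma\dd A_b=\pi^2\phi .
\end{equation}
\item For every $R>0$, the area of $Y\cap\{|h|<R\}$ is at most $2\pi R^2+32R\sqrt\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\Sigma$ we have $\dd a\wedge\dd b=0$, and hence $\dd A_b=\frac1{2i}\dd(h\,\dd b)$. We apply Stokes' theorem to the part of $\Sigma$ between a level set $\{|h|=\varepsilon\}$ and a large circle $\{|a|=R\}$. By Proposition~\ref{prop:half}\,(ii),
\[
\oint_{|a|=R}h\,\dd b\to2\pi i\cdot\pi\phi,\qquad R\to\infty .
\]
The inner boundary term is at most $\varepsilon$ times the length of $\Sigma\cap\{|h|=\varepsilon\}$. The set $Y\cap\{|h|\le1\}$ is compact, so this length is integrable over $0<\varepsilon<1$ by the coarea formula. Hence the inner term tends to zero along a sequence of regular values $\varepsilon\to0$. This proves \eqref{eq:sumrule}.

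(ii) Let $\mathcal A(R)$ be the area of $\Sigma\cap\{|h|<R\}$. On $\Sigma$ we have $\frac i2\dd h\wedge\dd\bar h=\dd A_a-\dd A_b$. The map $h\colon\Sigma\to\C\setminus\{0\}$ is proper, and it has degree one by Proposition~\ref{prop:half}\,(ii). Together with \eqref{eq:sumrule} this gives
\begin{equation}\label{eq:area1}
\mathcal A(R)=\pi R^2+2\int_{\Sigma\cap\{|h|<R\}}\dd A_b\le\pi R^2+2\pi^2\phi .
\end{equation}
For a regular value $R$ of $|h|$, let $J(R)\ge0$ be the outward flux of $\nabla|h|$ through $\Sigma\cap\{|h|=R\}$. Since $|h|$ is subharmonic, $J$ is non-decreasing. In a local holomorphic coordinate we have $\frac14\Delta|h|^2=|a'|^2+|b'|^2$. The divergence theorem gives $\mathcal A(R)-\mathcal A(\varepsilon)=\frac12RJ(R)-\frac12\varepsilon J(\varepsilon)$, and letting $\varepsilon\to0$ we get $\mathcal A(R)=\frac12RJ(R)$. Thus $\mathcal A(R)/R$ is non-decreasing. Using \eqref{eq:area1} at $R'=R+\sqrt{2\pi\phi}$, we obtain
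\[
\mathcal A(R)\le\frac R{R'}\,\mathcal A(R')\le\pi R^2+2\pi\sqrt{2\pi\phi}\,R\le\pi R^2+16R\sqrt\phi .
\]
The set $h^{-1}(0)$ has zero area, so the claim follows from Proposition~\ref{prop:half}\,(i).
\end{proof}

\section{The exact Weyl formula and the index}\label{sec:weyl}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The first assertion is Proposition~\ref{prop:inertia}. By Proposition~\ref{prop:half}\,(iii), the integral of $N$ over $\C/\Gamma^*$ equals $\int_\Sigma\dd A_b$. So \eqref{eq:exact} is the sum rule \eqref{eq:sumrule}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
The lattice $\Gamma^*$ has a rectangular fundamental domain $P$ with sides $\pi/\sqrt\tau$ and $\pi\sqrt\tau$. Its diameter is at most $5\sqrt\tau$. Put $R:=10\sqrt\tau$.

\emph{Step 1: Reduction to zeros on lines.} For $\alpha\in[0,2\pi)$ let $\ell_\alpha(a,b):=ae^{i\alpha}+be^{-i\alpha}$. The complex line $\{\ell_\alpha=0\}$ consists of the points $(-te^{-i\alpha},te^{i\alpha})$, $t\in\C$. For all but finitely many $\alpha$ it is not contained in $X$. Let $m(\alpha)$ be the number of zeros of $D$ on this line with $|t|\le R$, counted with multiplicity, and let $\bar m$ be the mean of $m$ over $\alpha$.

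For real $t$ the corresponding operator is $H_{te^{i\alpha}}$. Its number of negative eigenvalues can change only where it has a kernel, and at most by the dimension of that kernel. Hence
\[
\nul F\le m(\alpha),\qquad|N(te^{i\alpha})-N(0)|\le m(\alpha),\qquad0\le t\le R .
\]
The translates of $P$ which meet the disk $\{|b|\le R/2\}$ cover it and lie in $\{|b|\le R\}$. There are at least $R^2/(4\pi)$ of them. By \eqref{eq:exact},
\[
|N(0)-\phi|\le\frac1{\pi^2}\int_P|N-N(0)|\,\dd A\le\frac4{\pi R^2}\int_{|b|\le R}|N-N(0)|\,\dd A\le4\bar m .
\]
It remains to show that $\bar m\le C(R^2+R\sqrt\phi)$.

\emph{Step 2: Averaging over the lines.} Let $B_r$ be the ball of radius $r$ about the origin of $\C^2$. Choose $\chi\in C_0^\infty(B_{3R})$ with $\chi\ge0$, $\chi=1$ on $B_{2R}$ and second derivatives bounded by $C/R^2$. Since $X$ has multiplicity one, the zeros of $D$ on the line correspond, with multiplicities, to the zeros of $\ell_\alpha$ on the normalization of $X$. There $\frac1{2\pi}\Delta\log|\ell_\alpha|$ is the counting measure of these zeros, so
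\[
m(\alpha)\le\frac1{2\pi}\int_X\log\frac{|\ell_\alpha|}R\;\Delta_X\chi .
\]
Here $\Delta_X$ is the Laplacian of the induced metric. As $X$ is a complex curve, $|\Delta_X\chi|\le C/R^2$.

By Jensen's formula, the mean of $\log|\ell_\alpha|$ over $\alpha$ is $\log\max\{|a|,|b|\}$. On $B_{3R}\setminus B_{2R}$, which contains the support of $\Delta_X\chi$, this differs from $\log R$ by at most $C$. Therefore
\[
\bar m\le CR^{-2}\Area(X\cap B_{3R}).
\]
The ball $B_{3R}$ lies in $\{|h|<5R\}$, and its projection to $\C^2/\Gamma^*$ is at most $CR^2$-to-one. By Lemma~\ref{lem:sumrule}\,(ii) we conclude that $\bar m\le C(R^2+R\sqrt\phi)$.
\end{proof}

\section{The conformal spectrum}\label{sec:conformal}

For a bounded function $V\ge0$ on a closed Riemannian surface $M$, let $\ind(M,V)$ be the number of negative eigenvalues of $-\Delta-V$. It depends only on the conformal class and on the measure $V\dd A$. Besides \eqref{eq:gap}, we use the following two known results.

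\begin{enumerate}[label=\textup{(\Alph*)}]
\item Let $k\in\N$. Suppose that $\Lambda_k(M,c)>\Lambda_{k-1}(M,c)+8\pi$, or that $\Lambda_k(M,c)$ is attained by a Riemannian metric. Then there is a harmonic map $F\colon(M,c)\to S^n$, for some $n$, with
\[
\int_M|\nabla F|^2=\Lambda_k(M,c),\qquad\ind(M,|\nabla F|^2)\le k .
\]
The first case is the existence theorem of Petrides \cite{Petrides} and of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP2}. The second case is due to El Soufi and Ilias \cite{EI}.

\item If $V\ge0$ is continuous on $S^2$, then $\int_{S^2}V\le8\pi\ind(S^2,V)$. For smooth positive $V$ this is the inequality $\Lambda_k(S^2)\le8\pi k$ of \cite{KNPP1}. The general case follows by approximation.
\end{enumerate}

Theorem~\ref{thm:index} gives no information when $\phi$ is at most a multiple of $\tau$. In that range the torus can be cut open at a bounded cost and compared with the sphere.

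\begin{lemma}\label{lem:cut}
Let $V\ge0$ be a smooth function on a torus $T$ with $\tau(c)=\tau$. Then
\[
\ind(T,V)\ge\frac1{8\pi}\int_TV-C\Bigl(1+\frac1\tau\int_TV\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume $V\not\equiv0$. After rescaling, $T$ is the quotient of the cylinder $\R\times(\R/2\pi\Z)$ by $(x,y)\mapsto(x+L,y+y_0)$, where $L=2\pi\tau$. We use the fundamental domain $0\le x\le L$ and put $d(x):=\min\{x,L-x\}$. By averaging over the position of the circle $x=0$, we can arrange that
\[
\mu:=\int_TVe^{-d}\le\frac2L\int_TV .
\]

\emph{Step 1: Sources on the sphere.} Let $V':=(1-e^{-d})V$ for $0\le x\le L$, and $V':=0$ on the rest of the cylinder. The cylinder is conformal to a twice punctured sphere. By (B), the number $k':=\ind(S^2,V')$ satisfies $8\pi k'\ge\int_TV-\mu$.

Let $\mathcal F$ be the space of functions $f=V'u$, where $u$ is a real linear combination of eigenfunctions of $-\Delta u=\lambda V'u$ on $S^2$ with $0<\lambda<1$. Then $\dim\mathcal F=k'-1$, and all elements of $\mathcal F$ have integral zero. Let $\mathcal E_S(f)$ and $\mathcal E_T(f)$ be the Dirichlet energies of the solutions of $-\Delta\psi=f$ on the sphere and on the torus. Expanding in eigenfunctions, we find for $0\ne f\in\mathcal F$ that
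\begin{equation}\label{eq:slack}
\mathcal E_S(f)>\int\frac{f^2}{V'}=\int\frac{f^2}V+\|f\|_*^2,\qquad\|f\|_*^2:=\int\frac{f^2}{V(e^d-1)} .
\end{equation}
These integrals are taken over the set where $V'>0$.

\emph{Step 2: Comparing the energies.} Write $f=\sum_jf_j(x)e^{ijy}$. The contributions of the mode $j=0$ to $\mathcal E_S$ and $\mathcal E_T$ agree if the primitive $\int_0^xf_0$ has mean zero on $[0,L]$. We impose this linear condition.

For $j\ne0$ the Green function on the cylinder is $e^{-|j||x-x'|}/(2|j|)$. The one on the torus is obtained by adding its translates by $mL$, $m\neq0$, multiplied by unimodular factors. For $m\ge1$ we have
\[
e^{-|j|(x-x'+mL)}=e^{-|j|(m-1)L}\,e^{-|j|x}\,e^{-|j|(L-x')},
\]
and similarly for $m\le-1$. Since $L\ge5$, it follows that
\[
|\mathcal E_T(f)-\mathcal E_S(f)|\le\mathcal R(f):=C\sum_{j\ne0}\bigl(|\xi_j(f)|^2+|\eta_j(f)|^2\bigr),
\]
where $\xi_j(f)=\int fe^{-|j|x-ijy}$ and $\eta_j(f)=\int fe^{-|j|(L-x)-ijy}$.

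With respect to $\|\cdot\|_*$, both functionals have squared norm at most $\int V(e^d-1)e^{-2|j|d}$. So the trace of the quadratic form $\mathcal R$ relative to $\|\cdot\|_*^2$ is at most
\[
C\int_TV\,\frac{e^d-1}{e^{2d}-1}\le C\mu .
\]
Hence $\mathcal R(f)\le\|f\|_*^2$ on a subspace of codimension at most $C\mu$.

\emph{Step 3: Test functions.} By \eqref{eq:slack} and Step~2, there is a subspace of $\mathcal F$ of dimension at least $k'-2-C\mu$ whose non-zero elements satisfy $\mathcal E_T(f)>\int f^2/V$. For such an $f$, let $\psi$ be the solution of $-\Delta\psi=f$ on $T$ with mean zero. Then
\[
\mathcal E_T(f)^2=\Bigl(\int f\psi\Bigr)^2\le\int\frac{f^2}V\int V\psi^2<\mathcal E_T(f)\int V\psi^2 ,
\]
so $\int|\nabla\psi|^2<\int V\psi^2$. Thus $\ind(T,V)\ge k'-2-C\mu$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:uniform}
There are absolute constants $C_1$ and $C_2$ such that every non-constant harmonic map $F$ from a torus to a sphere has the following properties:
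\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\phi>C_1\tau$, then $\ind F>\phi/2$.
\item In all cases, $\ind F\ge\phi/2-C_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), choose $C_1$ so large that the right-hand side in Theorem~\ref{thm:index} is smaller than $\phi/2$ whenever $\phi>C_1\tau$. For (ii) we may then assume $\phi\le C_1\tau$, and we apply Lemma~\ref{lem:cut} with $V=|\nabla F|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conformal}]
Suppose that one of the two assertions fails for some $k$. By \eqref{eq:gap} and (A), there is a harmonic map $F$ with $\ind F\le k$ and $4\pi\phi=\Lambda_k(T^2,c)\ge8\pi k$. Hence $\ind F\le k\le\phi/2$. Proposition~\ref{prop:uniform}\,(i) gives $\phi\le C_1\tau$, and so $k\le C_1\tau/2$. The theorem follows with $C_0=C_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
The lower bound follows from \eqref{eq:gap} and the equilateral flat torus. For the upper bound we fix $c$ and show by induction that $\Lambda_k(T^2,c)\le8\pi(k+C_2)$. This is clear for $k=0$, and the induction step is trivial if \eqref{eq:gap} is an equality. Otherwise, (A) and Proposition~\ref{prop:uniform}\,(ii) give
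\[
\Lambda_k(T^2,c)=4\pi\phi\le8\pi(\ind F+C_2)\le8\pi(k+C_2). \qedhere
\]
\end{proof}

\section{Extensions and other consequences}\label{sec:extensions}

\subsection{Examples and sharpness}

Let $F=(\re e_\gamma,\operatorname{Im}e_\gamma)\colon T\to S^1$ with $0\ne\gamma\in\Gamma^*$. Then
\[
H_be_\beta=\bigl(|b+\beta|^2-|\gamma|^2\bigr)e_\beta,\qquad K_be_\beta=\frac{\gamma^2}{\gamma^2-(b+\beta)^2}\,e_\beta .
\]
The eigenvalue of $K_b$ has real part larger than $\frac12$ exactly when $|b+\beta|<|\gamma|$. In this example $\Sigma$ is a punctured disk of radius $|\gamma|$, and \eqref{eq:exact} states that the mean number of lattice points in a translated disk is its normalized area.

Now take the rectangular torus with sides $2\pi\tau$ and $2\pi$, where $\tau\in\N$, and let $F=(\cos y,\sin y)$. Then $\phi=\pi\tau$ and $\ind F=2\tau-1$. So the error in Theorem~\ref{thm:index} can be of order $\tau$ when $\phi$ is comparable to $\tau$.

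Finally, fix any torus. Compose an elliptic function of degree two with the map $S^2\to S^{2l}$ given by the spherical harmonics of degree $l$. The result is a harmonic map with $\phi=2l(l+1)$ and $\nul F\ge2l+1$. So for fixed $\tau$ the term $\sqrt\phi$ cannot be replaced by one of lower order.

\subsection{The Morse index of minimal and constant mean curvature tori}

Let $A$ denote the second fundamental form of an immersed surface. By the index of a minimal surface in $S^3$ we mean the number of negative eigenvalues of $-\Delta-|A|^2-2$. For a surface of constant mean curvature in $\R^3$ we use $-\Delta-|A|^2$, without a volume constraint. Upper bounds for the index of minimal surfaces which are linear in the area are known in great generality \cite{EM}. For tori we obtain the exact leading term.

\begin{corollary}
Let $M$ be an immersed minimal torus in $S^3$, or an immersed torus in $\R^3$ whose principal curvatures have constant mean one. Let $\tau$ be the parameter of its conformal class. Then
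\[
\Bigl|\ind M-\frac{\Area M}\pi\Bigr|\le C\bigl(\tau+\sqrt{\tau\Area M}\,\bigr),\qquad\ind M\ge\frac{\Area M}{2\pi}-C .
\]
\end{corollary}

\begin{proof}
Both spaces carry a global orthonormal frame of Killing fields. The normal components of these fields form a map $F\colon M\to S^2$ with $\Delta F+VF=0$, where $V=|A|^2+2$ in the first case and $V=|A|^2$ in the second. Since $|F|=1$, this forces $V=|\nabla F|^2$, so $F$ is harmonic. In both cases the Gauss equation gives $V=4-2K$, where $K$ is the Gauss curvature. By the Gauss--Bonnet theorem, $\phi=\Area M/\pi$. Now apply Theorem~\ref{thm:index} and Proposition~\ref{prop:uniform}\,(ii).
\end{proof}

\subsection{Relation to the spectral curve of a harmonic torus}

The operator $K_b$ comes from the loop of flat connections which Pohlmeyer \cite{Pohlmeyer} and Uhlenbeck \cite{Uhlenbeck} associate with a harmonic map. Suppose that $H_{a,b}u=0$ and $K_bu=\kappa u$ with $\kappa\ne0,1$, and put $\zeta=1-1/\kappa$. By Lemma~\ref{lem:identities}\,(i), the function $v=\db_b^{-1}(u\,\db F)$ satisfies
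\[
\db_bv=(1-\zeta)(F\cdot v)\,\db F,\qquad\partial_av=(\zeta^{-1}-1)(\partial F\cdot v)\,F .
\]
This is that family of connections in a suitable gauge, with spectral parameter $\zeta$. The condition $\re\kappa>\frac12$ becomes $|\zeta|<1$. So $\Sigma$ corresponds to the part of the spectral curve over the unit disk, and Theorem~\ref{thm:exact} says that this part counts the negative eigenvalues.

The holonomy construction of the spectral curve degenerates when the holonomy does not depend on $\zeta$, as happens for holomorphic maps to $S^2$. Working with $K_b$ and $M_b$ covers these maps as well, and it requires no classification of harmonic tori.

\begin{thebibliography}{99}

\bibitem{Baur} M.~Baur, \emph{Exact eigenvalue counts for the disk}, arXiv:2611.38739 (2026).

\bibitem{CE} B.~Colbois and A.~El Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the `conformal spectrum'}, Ann. Global Anal. Geom. \textbf{24} (2003), 337--349.

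\bibitem{DKN} B.~A.~Dubrovin, I.~M.~Krichever and S.~P.~Novikov, \emph{The Schr\"odinger equation in a periodic field and Riemann surfaces}, Dokl. Akad. Nauk SSSR \textbf{229} (1976), 15--18.

\bibitem{EM} N.~Ejiri and M.~Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. \textbf{1} (2008), 223--239.

\bibitem{EI} A.~El Soufi and S.~Ilias, \emph{Laplacian eigenvalue functionals and metric deformations on compact manifolds}, J. Geom. Phys. \textbf{58} (2008), 89--104.

\bibitem{FLPP} D.~Ferus, K.~Leschke, F.~Pedit and U.~Pinkall, \emph{Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic $2$-tori}, Invent. Math. \textbf{146} (2001), 507--593.

\bibitem{GS} I.~C.~Gohberg and E.~I.~Sigal, \emph{An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e}, Math. USSR-Sb. \textbf{13} (1971), 603--625.

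\bibitem{Hassannezhad} A.~Hassannezhad, \emph{Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem}, J. Funct. Anal. \textbf{261} (2011), 3419--3436.

\bibitem{Hitchin} N.~J.~Hitchin, \emph{Harmonic maps from a $2$-torus to the $3$-sphere}, J. Differential Geom. \textbf{31} (1990), 627--710.

\bibitem{KLO} C.-Y.~Kao, R.~Lai and B.~Osting, \emph{Maximization of Laplace--Beltrami eigenvalues on closed Riemannian surfaces}, ESAIM Control Optim. Calc. Var. \textbf{23} (2017), 685--720.

\bibitem{Karpukhin} M.~Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. \textbf{223} (2021), 335--377.

\bibitem{KNPP1} M.~Karpukhin, N.~Nadirashvili, A.~V.~Penskoi and I.~Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. \textbf{118} (2021), 313--333.

\bibitem{KNPP2} M.~Karpukhin, N.~Nadirashvili, A.~V.~Penskoi and I.~Polterovich, \emph{Conformally maximal metrics for Laplace eigenvalues on surfaces}, Surveys in Differential Geometry \textbf{24}, International Press, 205--256.

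\bibitem{Korevaar} N.~Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993), 73--93.

\bibitem{Krichever} I.~M.~Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys \textbf{44} (1989), no.~2, 145--225.

\bibitem{MontielRos} S.~Montiel and A.~Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, in: Global Differential Geometry and Global Analysis, Lecture Notes in Math. \textbf{1481}, Springer, 1991, 147--174.

\bibitem{Nadirashvili} N.~Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. \textbf{6} (1996), 877--897.

\bibitem{OS} A.~Ostrowski and H.~Schneider, \emph{Some theorems on the inertia of general matrices}, J. Math. Anal. Appl. \textbf{4} (1962), 72--84.

\bibitem{Petrides} R.~Petrides, \emph{On the existence of metrics which maximize Laplace eigenvalues on surfaces}, Int. Math. Res. Not. IMRN (2018), no.~14, 4261--4355.

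\bibitem{Pohlmeyer} K.~Pohlmeyer, \emph{Integrable Hamiltonian systems and interactions through quadratic constraints}, Comm. Math. Phys. \textbf{46} (1976), 207--221.

\bibitem{Uhlenbeck} K.~Uhlenbeck, \emph{Harmonic maps into Lie groups: classical solutions of the chiral model}, J. Differential Geom. \textbf{30} (1989), 1--50.

\end{thebibliography}

\end{document}
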